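\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ST}{\mathsf{T}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\fo}{f_{\rm out}}

\begin{document}

\title{\bf Condensation of the Hard-Sphere Boltzmann Gas in a Confining Potential of Finite Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

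\begin{abstract}
We determine the large-time behavior of DiPerna--Lions solutions of the three-dimensional hard-sphere Boltzmann equation in a generic analytic potential well of depth $U$, whose rim absorbs the particles that reach it. The data have arbitrary size and no a priori bound is assumed. Every solution converges to a Dirac mass at rest at the bottom of the well. This mass is positive whenever the initial energy per particle is less than $U$. Along a set of times of density one, the solution approaches in $L^1$ a Maxwell--Boltzmann distribution of temperature at most $(U+o(1))/\log t$, and the entropy inequality gives a matching lower bound on the energy along a sequence of times. This is a rigorous form of evaporative cooling. The proof rests on a Cercignani-type inequality in the Hellinger distance and on a Korn-type inequality valid on arbitrary measurable sets.
\end{abstract}

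{\small {\it Keywords:} Boltzmann equation; confining potential; large data; hypocoercivity; evaporative cooling}

\tableofcontents

\section{Introduction}

\noindent{\it 1.1 Problems.} We study the Boltzmann equation with a potential force,
\begin{equation}\label{eq}
\pa_t f+\ST f=Q(f,f),\qquad \ST=\xi\cdot\na_x-\na V\cdot\na_\xi,
\end{equation}
for $f=f(t,x,\xi)\ge0$, with $t>0$, $x\in\Omega\subset\R^3$ and $\xi\in\R^3$. The collision operator is that of hard spheres:
\[
Q(f,f)=\int_{\R^3}\!\int_{S^2}|\xi-\xi_*|\,(f'f'_*-ff_*)\,d\sigma d\xi_*,\qquad
\xi',\xi_*'=\frac{\xi+\xi_*}{2}\pm\frac{|\xi-\xi_*|}{2}\sigma,
\]
where $d\sigma$ is the uniform probability measure. The potential $V$ is a well with bottom $V(0)=0$, and $\Omega$ is the part of the well below a level $U>0$. A particle that reaches $\pa\Omega$ is lost, and no particle enters.

Hypocoercivity theory for confined gases addresses the following question. Does a gas started from an arbitrary state approach a distribution proportional to $e^{-(|\xi|^2/2+V)/T}$, and with which temperature $T$? The theory has mostly treated small perturbations in wells of infinite depth. Our aim is to answer the question for large data in a well of finite depth, as used in experiments on trapped atoms.

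\bigskip

\noindent{\it 1.2 Literature.} Duan \cite{Du} proved exponential decay for a linearized Boltzmann model in a harmonic potential, using the macroscopic equations and a Korn-type inequality. Duan--Li \cite{DuL} treated asymmetric potentials. Carrapatoso, Dolbeault, H\'erau, Mischler, Mouhot and Schmeiser \cite{C6} classified the undamped modes for general potentials and obtained constructive rates. He--Ji--Li \cite{HJL} studied the linearization with its true collision frequency, which vanishes at infinity, in radial anharmonic potentials. On the nonlinear side, Cao--He--Ji \cite{CHJ} proved the stability of time-periodic Maxwellians for the Landau equation in a harmonic potential. All these results are linear or perturbative.

For large data one has the solutions of DiPerna--Lions \cite{DL1,DL2}. In a closed vessel, compactness shows that they converge along subsequences to Maxwellians \cite{De,Li}, but it gives no rate and does not identify the temperature. Desvillettes--Villani \cite{DV} obtained rates for solutions that are assumed to obey uniform bounds. The recent low-regularity theory of Lee \cite{Le} also assumes such bounds.

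In physics, the loss of fast particles from a trap is known as evaporative cooling \cite{KD,LRW}. It is described by postulating that the gas stays close to a truncated Maxwellian. The loss rate is then of order $e^{-U/T}$, which suggests $T\approx U/\log t$. We know of no earlier derivation of this picture from \eqref{eq}.

\bigskip

\noindent{\it 1.3 Notations.} Set
\[
h(x,\xi)=\tfrac12|\xi|^2+V(x),\qquad \CM_T=Z_T^{-1}e^{-h/T},\qquad Z_T=\iint e^{-h/T}.
\]
Double integrals and the norms $\|\cdot\|_p$ are taken over $\Omega\times\R^3$ unless stated otherwise. A \emph{Maxwellian} is a function $e^{a+b\cdot\xi+c|\xi|^2}$ of $\xi$ with $c<0$. The density, mass, energy and entropy are
\[
\rho=\int f\,d\xi,\qquad m(t)=\iint f,\qquad E(t)=\iint hf,\qquad H(t)=\iint f\log f .
\]
We also use
\begin{gather*}
\nu=\int|\xi-\xi_*|f_*\,d\xi_*,\qquad \sd=\int\!\!\int|\xi-\xi_*|\big(\sqrt{f'f_*'}-\sqrt{ff_*}\big)^2d\sigma d\xi_*,\\
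\CD(t,x)=\int\sd\,d\xi,\qquad D(t)=\int_\Omega\CD\,dx .
\end{gather*}
Since $4(\sqrt y-\sqrt z)^2\le(y-z)\log(y/z)$, the quantity $D$ is at most the entropy production. The outgoing boundary is $\Ga_+=\{x\in\pa\Omega,\ \xi\cdot n(x)>0\}$, with measure $d\gamma=\xi\cdot n\,dSd\xi$. Constants $C,c>0$ may change from line to line. They depend only on $V$, $\Omega$ and the initial mass, energy and entropy. A set $\CS$ of times has \emph{density one} if $|\CS\cap[0,t]|/t\to1$.

\bigskip

\noindent{\it 1.4 Models.} We make two assumptions on the trap.

\medskip

\noindent\underline{(V1)} $\Omega$ is a bounded connected open set containing $0$, and $V$ is real analytic in a connected neighborhood of $\overline\Omega$. One has $V(0)=0$, $0\le V<U$ in $\Omega$, and $V=U$ on $\pa\Omega$. The origin is the only critical point in $\overline\Omega$, and $\na^2V(0)>0$.

\medskip

\noindent\underline{(V2)} The following twelve functions are linearly independent:
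\[
1,\quad |x|^2,\quad 2V+x\cdot\na V,\quad x_i,\quad \pa_iV,\quad (x\times\na V)_i\qquad(i=1,2,3).
\]

\medskip

By (V1), $\pa\Omega$ is smooth, $V\ge c|x|^2$ and $|\na V|\ge c|x|$ on $\overline\Omega$. Condition (V2) is generic. It excludes the symmetries that produce rotating or oscillating Maxwellians; an asymmetry condition serves the same purpose in \cite{DuL}. Both assumptions hold for the Gaussian optical trap $V=U_0(1-e^{-\sum_i x_i^2/w_i^2})$ with distinct $w_i>0$ and $U<U_0$.

By a \emph{solution} we mean a function $0\le f\in C([0,\infty);L^1)$ with finite initial energy and entropy that has the following properties.
\begin{itemize}
\item[(S1)] Along almost every characteristic of $\pa_t+\ST$, during each stay in $\Omega$, $f$ is absolutely continuous with derivative $Q(f,f)$. It vanishes at the point of entry. Its value at the point of exit is denoted by $f_\gamma$.
\item[(S2)] $m(t)+\int_0^t\int_{\Ga_+}f_\gamma\,d\gamma ds=m(0)$.
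\item[(S3)] There is a nonincreasing function $\CE\ge E$ with $\CE(0)=E(0)$ such that $\int_s^t\int_{\Ga_+}hf_\gamma\le\CE(s)-\CE(t)$ for $s\le t$, and such that, in distributions,
\begin{equation}\label{virial}
\frac{d}{dt}\iint x\cdot\xi\,f=2\CE-\iint(2V+x\cdot\na V)f-\int_{\Ga_+}x\cdot\xi\,f_\gamma\,d\gamma .
\end{equation}
\item[(S4)] $H(t)+\int_0^tD\,ds+\int_0^t\int_{\Ga_+}f_\gamma\log f_\gamma\,d\gamma ds\le H(0)$.
\end{itemize}
Classical solutions that decay rapidly in $\xi$ satisfy these with $\CE=E$. They are also the properties delivered, for every datum of finite mass, energy and entropy, by the DiPerna--Lions construction \cite{DL1,DL2}; see \cite{Ha,Mi} for boundaries and forces. There (S1) is the mild form of the equation. The balance laws hold for the approximate solutions and pass to the limit by weak compactness and convexity. The function $\CE$ is the limit of their energies, so $\CE-E$ is the usual energy defect \cite{LM}. Our proofs use only (S1)--(S4).

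\bigskip

\noindent{\it 1.5 Main results.} By (S2), $m(t)$ decreases to a limit $m_\infty$.

\begin{theorem}[condensation]\label{thm1}
Assume {\rm(V1)} and {\rm(V2)}. For every solution, $m_\infty\ge m(0)-E(0)/U$, and there are $a>0$ and $C$ such that
\begin{equation}\label{rate}
E(t)\le\CE(t)\le C(\log t)^{-a}\qquad\text{for all }t\ge2 .
\end{equation}
Hence $f(t)\to m_\infty\,\de_{x=0}\otimes\de_{\xi=0}$ weakly as measures when $t\to\infty$. If $m_\infty>0$, in particular if $E(0)<Um(0)$, then $H(t)\to+\infty$.
\end{theorem}

\begin{theorem}[profile and cooling law]\label{thm2}
Assume {\rm(V1)} and {\rm(V2)}, and let $f$ be a solution with $m_\infty>0$.

\medskip

\noindent{\rm(a)} There are a set $\CS$ of density one and temperatures $T(t)$ such that, as $t\to\infty$ in $\CS$,
\[
\|f(t)-m_\infty\CM_{T(t)}\|_1\to0,\qquad t^{-o(1)}\le T(t)\le\frac{U+o(1)}{\log t}.
\]
In particular $\|f(t)\|_\infty\ge c(\log t)^3$ for large $t\in\CS$.

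\medskip

\noindent{\rm(b)} One has
\begin{equation}\label{sharp}
\limsup_{t\to\infty}\CE(t)\log t\ge3m_\infty U,
\end{equation}
with equality if $\log\|f(t)\|_\infty=o(\log t)$.
\end{theorem}

The energy of $m_\infty\CM_T$ is $(3+o(1))m_\infty T$ as $T\to0$, so (a) and (b) display the same constant $U$. Theorem \ref{thm1} also shows that uniform bounds of the kind assumed in \cite{DV,Le} fail here for an open set of smooth data. If $E(0)<Um(0)$, a classical solution either breaks down in finite time or becomes unbounded in every $L^p$, $p>1$.

\begin{remark}\rm
We do not prove that $T(t)\log t\to U$ for every solution. A weak solution might hold a vanishing fraction of its mass in extremely dense clusters, and we cannot exclude that these affect the energy. This is the reason for the exponent $a$ in \eqref{rate} and for the growth condition in (b). Potentials that violate (V2), and wells of infinite depth, are not treated.
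\end{remark}

\bigskip

\noindent{\it 1.6 Strategy of proof.} The escaping particles carry entropy away and $H(t)$ is unbounded, so the usual compactness argument is not available. We proceed as follows.
\begin{itemize}
\item[\underline{Step 1}.] The entropy that leaves by time $t$ is $o(\log t)$. So nearly all the mass has phase-space density at most $t^{o(1)}$, while at most times the dissipation and the loss rate are at most $t^{-1+o(1)}$. Any estimate whose constant is polynomial in the density is therefore good enough.
\item[\underline{Step 2}.] We prove a nonlinear rigidity estimate with such constants. The microscopic part is controlled by Theorem \ref{thm.cerc}. The logarithms of the resulting local Maxwellians satisfy linear relations along characteristics, but only on a set that may be small and rough. Theorem \ref{thm.korn} handles such sets, and replaces the macroscopic equations and Korn inequality of the linear theory.
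\item[\underline{Step 3}.] The tail of the Maxwellian escapes at the rate $e^{-U/T}$, which bounds $T$. The virial identity turns this into a bound on $\CE$, and $\CE$ in turn controls the entropy in Step 1.
\end{itemize}

\section{Entropy and transport estimates}

Define
\[
\Lambda(t)=1+\int_0^t\frac{\CE(s)-\CE(t)}{1+s}\,ds .
\]
Since $\CE$ decreases to a limit, $\Lambda$ is nondecreasing and $\Lambda(t)=o(\log t)$.

\begin{lemma}\label{lem.ent}
For each $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{ent1}
H(t)+\int_0^tD\,ds\le C_\eps+\frac{1+\eps}{U}\Lambda(t).
\end{equation}
Moreover,
\begin{equation}\label{ent2}
\iint f(t)\log_+f(t)+\int_0^tD\,ds\le C\Lambda(t).
\end{equation}
\end{lemma}

\begin{proof}
For $z\ge0$ and $\beta>0$ one has $-z\log z\le\beta hz+e^{-\beta h}$. Apply this to $z=f_\gamma(s)$ with $\beta(s)=1+\frac{1+\eps}{U}\log(1+s)$. Since $V=U$ on $\pa\Omega$,
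\[
\int_{\Ga_+}e^{-\beta(s)h}d\gamma\le Ce^{-\beta(s)U}\le C(1+s)^{-1-\eps}.
\]
By Fubini's theorem and (S3),
\[
\int_0^t\beta(s)\int_{\Ga_+}hf_\gamma\,d\gamma ds\le E(0)+\int_0^t\beta'(s)\big(\CE(s)-\CE(t)\big)ds .
\]
Now (S4) gives \eqref{ent1}. The same pointwise inequality with $\beta=1$ bounds the integral of the negative part of $f\log f$ by $E(0)+C$. This gives \eqref{ent2}.
\end{proof}

For $(t,x,\xi)\in Y=[t_0,t_0+1]\times\Omega\times\R^3$ and $\ell>0$, follow the characteristic until time $t+\ell$, or until it exits if this happens first. Let $\tau$ and $\omega$ be the time integrals of $\nu$ and $\sd$ along this segment. Let $\fo$ be the exit value $f_\gamma$ if the segment ends by an exit, and $\fo=0$ otherwise.

\begin{lemma}\label{lem.line}
Along almost every such segment, the oscillation of $\sqrt f$ is at most $2\sqrt{(1+\tau)\omega}$. If $\int_{t_0}^{t_0+1+\ell}D\,dt+m(t_0)-m(t_0+1+\ell)\le\de$, then
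\begin{equation}\label{liou}
\int_Y(\omega+\fo)\le\ell\de,\qquad\int_{Y\cap\{|\xi|\le R\}}\tau\le C\ell R^4\quad(R\ge1).
\end{equation}
\end{lemma}

\begin{proof}
We use a splitting of $Q$ familiar from hydrodynamic limits \cite{GSR}. With $q=\sqrt{f'f_*'}-\sqrt{ff_*}$ one has $f'f_*'-ff_*=q^2+2q\sqrt{ff_*}$. Hence
\[
|Q(f,f)|\le\sd+2\sqrt{f\nu\sd}.
\]
If $\omega=0$, then $f$ is constant on the segment. Otherwise the derivative of $\sqrt{f+\omega}$ along it is bounded by $\sd/(2\sqrt\omega)+\sqrt{\nu\sd}$. Since $0\le\sqrt{f+\omega}-\sqrt f\le\sqrt\omega$, the oscillation of $\sqrt f$ is at most $\frac32\sqrt\omega+\sqrt{\tau\omega}\le2\sqrt{(1+\tau)\omega}$.

The bounds on $\omega$ and $\tau$ follow from Liouville's theorem. Indeed, speeds along the segment are at most $R+\sqrt{2U}$, and $\iint_{|\xi|\le R}\nu\le CR^4$ by the mass and energy bounds. For $\fo$, parametrize by the exit point, the exit time $t_e$ and the time of flight $s\le\ell$. Then $dt\,dx\,d\xi=dt_e\,d\gamma\,ds$, and (S2) applies.
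\end{proof}

\begin{lemma}\label{lem.esc}
For each $\eps>0$ there are $\xi_\eps\in\R^3$, $r_\eps>0$ and $\ell_\eps\ge1$ with the following property. If $|x|\le r_\eps$ and $|\xi-\xi_\eps|\le r_\eps$, then $h(x,\xi)\le U+\eps$, and the characteristic from $(x,\xi)$ leaves $\overline\Omega$ before time $\ell_\eps$.
\end{lemma}

\begin{proof}
The Jacobi metric $2(U+\eps/2-V)|dx|^2$ is Riemannian near $\overline\Omega$. A shortest path from $0$ to $\pa\Omega$ is a geodesic that meets $\pa\Omega$ orthogonally. By Maupertuis' principle it is, after reparametrization, a characteristic of energy $U+\eps/2$. The crossing is transversal, so nearby characteristics also exit.
\end{proof}

We end this section with the short-time geometry of the flow. Extend $V$ from a neighborhood of $\overline\Omega$ to a smooth compactly supported function on $\R^3$, and let $(X_s,\Xi_s)(x,\xi)$ be the Hamiltonian flow. Fix $s_0\in(0,1/2]$ so small that, for $0<|s|\le s_0$,
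\begin{equation}\label{flow}
|\pa_\xi X_s-sI|\le\tfrac{|s|}2,\qquad|\pa_xX_s|,\,|\pa_\xi\Xi_s|\le2,\qquad|\Xi_s(x,0)|\ge\tfrac{|s|}2|\na V(x)|.
\end{equation}
Then $\xi\mapsto X_s(x,\xi)$ is a diffeomorphism of $\R^3$. The image of $\{|\xi|\le R\}$ contains the ball of radius $|s|R/2$ about $X_s(x,0)$. Put
\[
J=[0,s_0/4],\qquad J'=[3s_0/4,s_0].
\]
An \emph{edge} is a point $(t,x,\xi,s)\in J\times\Omega\times\R^3\times[s_0/2,s_0]$. Its endpoints are $p=(t,x)$ and $p'=(t+s,X_s(x,\xi))$, and its velocities there are $\xi$ and $\xi'=\Xi_s(x,\xi)$. In the context of edges, a prime always has this meaning. The map $(t,x,\xi,s)\mapsto(p,p')$ is a diffeomorphism onto its image, with Jacobian bounded above and below. If the characteristic of an edge stays in $\overline\Omega$, its speed is bounded by a constant $R_0$.

\section{Rigidity of weakly dissipating solutions}

This section proves the main estimate, using the two inequalities of Section \ref{sec.app}.

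\begin{proposition}\label{prop}
There is a constant $N\ge1$ such that, for each $\eps\in(0,1)$, there are $L\ge2$ and $A_0$ with the following property. Let $A\ge A_0$ and $e^{-A}\le\de\le A^{-2N}$, and suppose that
\[
\int_{t_0}^{t_0+L}D\,dt+m(t_0)-m(t_0+L)\le\de .
\]
Then there is a temperature $T$ such that
\begin{gather}
A^{-2}\le T\le\frac{U+\eps}{\log(1/\de)-N\log A},\label{prop1}\\
\int_{t_0+J}\|f(t)-m(t_0)\CM_T\|_1\,dt\le C\Big(\frac1A+\mu\Big),\qquad \mu=\int_{t_0+J}\iint_{f>A}f .\label{prop2}
\end{gather}
\end{proposition}

\begin{proof}
Translate time so that $t_0=0$, and take $L=1+\ell_\eps$. Put $B=A^K$, where the constant $K\ge12$ is fixed in Step 4. The constants $C$ and $c$ in Steps 1--4 do not depend on $K$ or $\eps$. The exponent $N$ is chosen last, so $\de$ is smaller than any fixed negative power of $B$ that occurs. We always take $A$ large.

\medskip

\noindent{\it Step 1.} Local Maxwellians. Call $p=(t,x)\in[0,1]\times\Omega$ \emph{regular} if
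\[
\rho(p)\le B,\qquad\CD(p)\le B\de,\qquad|\{\xi:f(p,\xi)\ge1/(2B)\}|\ge1/B .
\]
At such a point $\rho\ge1/(2B^2)$. Let $r$ be the half-mass radius of $f(p,\cdot)$, defined in Section \ref{sec.app}. Let $R=cB^{-1/3}$ be the radius of a ball of volume $1/(2B)$. Outside any such ball, $f(p,\cdot)$ has mass at least $1/(4B^2)$. So either $r>R/2$, or \eqref{tail} gives
\[
\frac1{4B^2}\le CB^{5/3}r^2+CB^{10/3}\de .
\]
In both cases $r\ge B^{-2}$. Theorem \ref{thm.cerc} then provides a Maxwellian $M_p$ with
\begin{equation}\label{loc}
\int\big(\sqrt{f(p,\xi)}-\sqrt{M_p(\xi)}\big)^2d\xi\le B^6\de .
\end{equation}
Choosing from a countable dense family makes $M_p$ measurable in $p$. By \eqref{loc}, $\int|f-M_p|d\xi\le\de^{1/3}$, and the mass of $M_p$ lies in $[\rho/2,2\rho]$. Write
\begin{equation}\label{psi}
\log M_p(\xi)=\Psi_p(\xi)=\al_p+b_p\cdot\xi-\beta_ph(x,\xi).
\end{equation}

Let $Y_B$ be the set of $(p,\xi)$ such that $|\xi|\le R_0$, $f\ge1/(2B)$, and either $p$ is not regular or $|\log f-\Psi_p|>\de^{1/4}$. Then
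\begin{equation}\label{YB}
|Y_B|\le C/B .
\end{equation}
Indeed, the first two conditions of regularity fail on a set of $p$ of measure at most $C/B$, by Chebyshev's inequality. Where the third fails, the fiber of $Y_B$ has measure less than $1/B$. At a regular point the fiber has measure at most $CB^7\de^{1/2}$, by \eqref{loc}.

\medskip

\noindent{\it Step 2.} Transport. Call an edge \emph{loaded} if $|\xi|\le B$ and $f(p,\xi)\ge1/B$. Call it \emph{good} if both endpoints are regular and
\begin{equation}\label{good}
|b_p|+|b_{p'}|+|\al_p-\al_{p'}|+|\beta_p-\beta_{p'}|\le\de^{1/5}.
\end{equation}
We claim that the loaded edges which are not good have measure at most $C/B$.

Apply Lemma \ref{lem.line} with $\ell=s_0$. Outside a set of measure $C/B$, a loaded edge satisfies $\tau\le B^5$ and $\omega+\fo\le B\de$. Along such an edge, $\sqrt f$ varies by at most $3B^3\de^{1/2}$. The characteristic cannot exit, since that would give $\fo\ge1/(2B)$. Hence its speed is at most $R_0$, and
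\[
f(p',\xi')\ge1/(2B),\qquad|\log f(p',\xi')-\log f(p,\xi)|\le\de^{1/4}.
\]
By \eqref{YB} and Liouville's theorem, after removing another set of measure $C/B$, neither $(p,\xi)$ nor $(p',\xi')$ lies in $Y_B$. On the remaining edges both endpoints are regular and
\[
|\Psi_p(\xi)-\Psi_{p'}(\xi')|\le3\de^{1/4}.
\]
Theorem \ref{thm.korn}, with $\eta=3\de^{1/4}$ and $\sigma=1/B$, proves the claim.

\medskip

\noindent{\it Step 3.} The points that carry the mass. Call $p\in J\times\Omega$ \emph{typical} if the following hold:
\begin{itemize}
\item[(i)] $\rho(p)\ge1/A$, and at least $9/10$ of the mass of $f(p,\cdot)$ lies in $\{f\le A,\ |\xi|\le A\}$;
\item[(ii)] the $(\xi,s)$ for which the edge from $p$ is loaded but not good have measure at most $B^{-1/2}$.
\end{itemize}
Condition (i) implies $\rho\le CA^4$. By Step 2, (ii) fails on a set of $p$ of measure at most $CB^{-1/2}$. The energy bound gives $\iint_{|\xi|>A}f\le C/A^2$. Therefore
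\begin{equation}\label{nontyp}
\int_{\{p\in J\times\Omega\ \text{not typical}\}}\rho\,dp\le C/A+10\mu .
\end{equation}
If there is no typical point, the proposition follows with $T=A^{-2}$, because $\de\ge e^{-A}$. So assume that there is one.

Let $p=(t,x)$ be typical, and put $T_p=1/\beta_p$. By (i), its loaded edges have measure at least $cA^{-2}$, so by (ii) one of them is good. Thus $p$ is regular and $|b_p|\le\de^{1/5}$.

The Maxwellian $M_p$ has temperature $T_p$ and mean velocity $T_pb_p$. Since it is $\de^{1/3}$-close to $f(p,\cdot)$ in $L^1$, condition (i) has two consequences. First, most of the mass of $M_p$ lies in $\{|\xi|\le A\}$, so $T_p\le CA^2$. Second, a ball of radius $C\sqrt{T_p}$ contains at least $\rho/2$ of the mass of $f1_{f\le A}$, so $\rho\le CAT_p^{3/2}$. The maximum of $M_p$ is comparable to $\rho T_p^{-3/2}$ and to $M_p(0)$. Hence
\begin{equation}\label{par}
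A^{-2}\le T_p\le A^3,\qquad A^{-5}\le e^{\al_p-\beta_pV(x)}\le A^2 .
\end{equation}

Say that a regular point $p'$ is \emph{matched} with $p$ if \eqref{good} holds. If $|\xi|^2\le T_p\log B$, then $|\xi|\le B$ and $M_p(\xi)\ge\frac12A^{-5}B^{-1/2}\ge4/B$. By \eqref{loc}, these velocities give loaded edges outside a set of measure $B^7\de$. So by (ii), all points of
\[
W_p=\{(t+s,X_s(x,\xi)):\ s_0/2\le s\le s_0,\ |\xi|^2\le T_p\log B\}
\]
are matched with $p$, except for a set of measure at most $CB^{-1/2}$.

We now show that $x$ is close to the bottom of the well. Consider the points $p'=(t+s,y)\in W_p$ reached with $|\xi|^2\le T_p$. The matched ones have measure at least $cT_p^{3/2}$, since $B^{-1/2}\le A^{-6}$. For these, \eqref{flow} gives $|\xi'|\ge c|x|-2\sqrt{T_p}$. Conservation of $h$ then gives
\[
V(y)\le V(x)-c|x|^2+CT_p .
\]
Consequently
\[
\rho(p')\ge\tfrac12\int M_{p'}\,d\xi\ge cT_p^{3/2}e^{\al_p-\beta_pV(y)}\ge cT_p^{3/2}A^{-5}e^{c\beta_p|x|^2}.
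\]
Integrate over these points. The total mass is bounded, so $e^{c\beta_p|x|^2}\le CA^{11}$. With \eqref{par} we obtain
\begin{equation}\label{core}
|x|^2\le CT_p\log A,\qquad A^{-5}\le e^{\al_p}\le A^C .
\end{equation}

\medskip

\noindent{\it Step 4.} A single Maxwellian. By \eqref{par}, \eqref{core} and $V\ge c|y|^2$, there is a constant $C_1\ge1$ such that, for every typical $p$, the function $e^{\al_p-\beta_ph(y,\xi)}$ has mass at most $1/A$ in the region $|y|^2\ge C_1T_p\log A$. Its spatial density is at most $A^C$.

We have $|X_s(x,0)|\le2|x|$ and $\log B=K\log A$. So by \eqref{flow} and \eqref{core}, we can fix $K$ so large that
\begin{equation}\label{cover}
W_p\supset J'\times\{|y|^2\le C_1T_p\log A\}\supset J'\times\{|y|\le1/A\}
\end{equation}
for every typical $p$, and also $A^CB^{-1/2}\le1/A$.

The last set in \eqref{cover} has measure $cA^{-3}$. Hence any two typical points have a common matched point, and their parameters $(\al,\beta)$ differ by at most $2\de^{1/5}$. Fix one typical point $p_0$, with parameters $\al$ and $\beta=1/T$, and set $\CM=e^{\al-\beta h}$.

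Let $p=(t,y)$ be typical or matched with $p_0$. Then $|\log(M_p/\CM)|\le C\de^{1/5}(1+|\xi|^2)$. By \eqref{loc}, \eqref{par} and \eqref{core},
\[
\int|f(p,\xi)-\CM(y,\xi)|\,d\xi\le\de^{1/6}.
\]
Using \eqref{nontyp} on $J$ and \eqref{cover} on $J'$, we find
\[
\int_J\|(f-\CM)_+\|_1dt\le C/A+10\mu,\qquad\int_{J'}\|(\CM-f)_+\|_1dt\le C/A .
\]
The mass $m(t)$ varies by at most $\de$ on $[0,1]$. So these two bounds give $\big|\|\CM\|_1-m(0)\big|\le C(1/A+\mu)$. Finally,
\[
\|f(t)-\CM\|_1=2\|(f(t)-\CM)_+\|_1+\|\CM\|_1-m(t),
\]
and \eqref{prop2} follows.

\medskip

\noindent{\it Step 5.} Temperature. The lower bound in \eqref{prop1} is contained in \eqref{par}. For the upper bound, apply Lemma \ref{lem.line} with $\ell=\ell_\eps$, and take $A\ge1/r_\eps$. Let $Y_*$ be the set of $(p,\xi)$ such that
\[
p\in J'\times\{|y|\le1/A\}\text{ is matched with }p_0,\qquad|\xi-\xi_\eps|\le r_\eps,\qquad\tau\le A^4 .
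\]
By \eqref{cover} and \eqref{liou}, $|Y_*|\ge c_\eps A^{-3}$.

By Lemma \ref{lem.esc}, every characteristic issued from $Y_*$ exits, and $M_p(\xi)\ge\frac12A^{-5}e^{-\beta(U+\eps)}$ on $Y_*$. On the other hand, Lemma \ref{lem.line} gives
\[
M_p\le3\big(\sqrt{M_p}-\sqrt f\big)^2+12(1+A^4)\,\omega+3\fo\qquad\text{on }Y_* .
\]
Integrating and using \eqref{loc} and \eqref{liou}, we get
\[
c_\eps A^{-8}e^{-(U+\eps)/T}\le C_\eps B^6\de .
\]
For $N\ge6K+9$ and $A\ge A_0(\eps)$, this is the upper bound in \eqref{prop1}.
\end{proof}

\section{Large-time behavior}

In this section we prove Theorems \ref{thm1} and \ref{thm2}.

\bigskip

\noindent{\it 4.1 Energy at most times.} Fix $\eps\in(0,1)$ and $0<\kappa\le1/(4N)$, and take $L$ from Proposition \ref{prop}. Call a time $s$ \emph{quiet} if
\[
\int_s^{s+L}D\,dt+m(s)-m(s+L)+\CE(s)-\CE(s+L)\le\de:=\frac{(\log s)^2}{s}.
\]
By \eqref{ent2}, the integral of the left side over $s\in[0,t]$ is $O(\log t)$. So the times in $[t/2,t]$ that are not quiet have measure $O(t/\log t)$, and quiet times have density one.

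For a large quiet $s$, apply Proposition \ref{prop} with $t_0=s$ and $A=s^\kappa$. We obtain $T=T_s$ with
\begin{equation}\label{Ts}
s^{-2\kappa}\le T_s\le\frac{U+\eps}{(1-N\kappa-o(1))\log s},
\end{equation}
and, by \eqref{ent2},
\begin{equation}\label{eta}
\eta_s:=\int_{s+J}\|f(t)-m(s)\CM_{T_s}\|_1dt\le C(s^{-\kappa}+\mu),\qquad\mu\le\frac{C\Lambda(s+1)}{\kappa\log s}.
\end{equation}

\begin{lemma}\label{lem.en}
For large quiet $s$,
\begin{equation}\label{en}
\CE(s)\le3(1+\eps)m(s)T_s+C_\eps(s^{-\kappa}+\mu).
\end{equation}
\end{lemma}

\begin{proof}
Test \eqref{virial} against $\chi(t-s)$, where $\chi\ge0$ is a fixed smooth function of integral one supported inside $J$. The term $2\CE$ contributes at least $2\CE(s)-2\de$.

By Cauchy--Schwarz, (S2) and (S3), the boundary term is $O(\de)$. Since $\CM_T$ is even in $\xi$, we may replace $f$ by $f-m(s)\CM_{T_s}$ in $\iint x\cdot\xi f$. By Cauchy--Schwarz, this term contributes at most $C\sqrt{\eta_s(\CE(s)+m(s)T_s)}$. Laplace's method gives
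\[
\iint(2V+x\cdot\na V)\CM_T=(6+o(1))T\qquad(T\to0).
\]
Altogether,
\[
2\CE(s)\le(6+o(1))m(s)T_s+C\sqrt{\eta_s(\CE(s)+m(s)T_s)}+C\eta_s+C\de .
\]
Young's inequality and \eqref{eta} give \eqref{en}.
\end{proof}

\bigskip

\noindent{\it 4.2 Proof of Theorem \ref{thm1}.} Since $h\ge U$ on $\Ga_+$, (S2) and (S3) give $U(m(0)-m(t))\le E(0)$. This is the bound on $m_\infty$.

Take $\eps=1/2$ and $\kappa=1/(4N)$. For large $t$ there is a quiet $s\in[t/2,t-1]$. The function $\CE$ is nonincreasing, and $\Lambda\ge1$ is nondecreasing. So \eqref{Ts}--\eqref{en} give
\[
\CE(t)\log(1+t)\le C_*\Lambda(t)
\]
for some constant $C_*$. Put $I(t)=1+\int_0^t\frac{\CE(s)}{1+s}ds$, so that $\Lambda=I-\CE\log(1+t)$. With $a=1/(1+C_*)$, the last inequality reads
\[
\CE(t)\log(1+t)\le(1-a)I(t),\qquad\text{that is,}\qquad\frac{I'(t)}{I(t)}\le\frac{1-a}{(1+t)\log(1+t)} .
\]
Hence $I(t)\le C(\log t)^{1-a}$, and \eqref{rate} follows. Since $h\ge c(|x|^2+|\xi|^2)$, the measure $f(t)$ converges to the Dirac mass.

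Finally, $Z_T\le CT^3$, and Jensen's inequality gives $H\ge m\log m-E/T-m\log Z_T$. Taking $T=E(t)$, we find
\begin{equation}\label{gibbs}
H(t)\ge3m(t)\log\frac1{E(t)}-C .
\end{equation}
If $m_\infty>0$, this tends to $+\infty$.\qed

\bigskip

\noindent{\it 4.3 Proof of Theorem \ref{thm2}.} (a) For $\eps\in(0,1)$, let $\CS_\eps$ be the set of times $t$ for which there is $T$ with
\[
t^{-\eps}\le T\le\frac{U+2\eps}{\log t},\qquad\|f(t)-m_\infty\CM_T\|_1\le\eps .
\]
Use Section 4.1 with $\kappa$ small in terms of $\eps$. Since $\Lambda(t)=o(\log t)$, we have $\eta_s\to0$ along quiet times. By \eqref{Ts} and Chebyshev's inequality, $|(s+J)\setminus\CS_\eps|\to0$ along quiet times. These have density one, so by Fubini's theorem $\CS_\eps$ has density one.

Choose $t_j\uparrow\infty$ so that the complement of $\CS_{1/j}$ has measure at most $t/j$ in $[0,t]$ for all $t\ge t_j$. The sets $\CS_{1/j}$ decrease with $j$. Therefore
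\[
\CS=\bigcup_{j\ge2}\CS_{1/j}\cap[t_j,t_{j+1})
\]
has density one and has the stated properties. For large $t\in\CS$, at least $m_\infty/2$ of the mass lies in $\{h\le CT(t)\}$. This set has volume at most $CT(t)^3$, which gives the bound on $\|f(t)\|_\infty$.

\medskip

(b) Suppose that \eqref{sharp} fails. Then for some $\vartheta<1$ we have $\CE(t)\le3\vartheta m_\infty U/\log t$ for all large $t$. This gives $\Lambda(t)\le C+3\vartheta m_\infty U\log\log t$. By \eqref{ent1},
\[
H(t)\le C_\eps+3(1+\eps)\vartheta m_\infty\log\log t .
\]
But \eqref{gibbs} gives $H(t)\ge3m_\infty\log\log t-C$. For $(1+\eps)\vartheta<1$ this is a contradiction.

If $\log\|f(t)\|_\infty=o(\log t)$, then $\mu=0$ in \eqref{en} for every $\kappa>0$ and all large $s$. For large $t$ there is a quiet $s\in[t/2,t]$, and $\CE(t)\le\CE(s)$. So \eqref{Ts} and \eqref{en} give
\[
\limsup_{t\to\infty}\CE(t)\log t\le\frac{3(1+\eps)m_\infty(U+\eps)}{1-N\kappa}.
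\]
Letting $\eps,\kappa\to0$ completes the proof.\qed

\section{Appendix: Cercignani and Korn-type inequalities}\label{sec.app}

\noindent{\it 5.1 The Cercignani-type inequality.} In this subsection $f=f(\xi)\ge0$ has mass $0<\rho<\infty$, and $\|\cdot\|$ is the $L^2$ norm. The \emph{half-mass radius} $r>0$ is the smallest radius of a ball that contains mass $\rho/2$. We denote the center of one such ball by $\xi_0$.

For hard spheres, the entropy production does not control the relative entropy linearly \cite{BC}. The known substitutes require moments, smoothness and lower bounds \cite{Vi}. In the Hellinger distance none of these is needed.

\begin{theorem}\label{thm.cerc}
There is an absolute constant $C$ such that
\begin{equation}\label{tail}
\int_{|\xi-\xi_0|\ge R}f\,d\xi\le C\Big(\frac{\rho r^2}{R^2}+\frac{\CD}{\rho R}\Big)\qquad(R\ge2r),
\end{equation}
and
\begin{equation}\label{cerc}
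\inf_{M\ {\rm Maxwellian}}\big\|\sqrt f-\sqrt M\big\|^2\le\frac{C\,\CD}{\rho r}.
\end{equation}
\end{theorem}

\begin{proof}
We follow the compactness scheme of Bianchi--Egnell \cite{BE}, and use the link between collision spheres and Strichartz norms exploited by Foschi \cite{Fo}.

Write $w=\xi-\xi_*$ and $\Pi G(\xi,\xi_*)=\int G(\xi',\xi_*')d\sigma$. The operator $\Pi$ is an orthogonal projection on $L^2(\R^6)$, and it commutes with multiplication by functions of $|w|$. With $\phi=\sqrt f$ and $F=\phi\otimes\phi$,
\[
\CD=2\int_{\R^6}|w|\,(F-\Pi F)^2 .
\]
Two classical facts will be used \cite{CIP}. Measurable collision invariants are combinations of $1,\xi,|\xi|^2$, and a nonzero integrable $f\ge0$ with $f'f_*'=ff_*$ is a Maxwellian. Also, for a Maxwellian $M$, the operator
\[
(\mathsf Kk)(\xi_*)=\int|w|\sqrt{M(\xi)}\;\Pi(\sqrt M\otimes k)(\xi,\xi_*)\,d\xi,
\]
which is a multiple of the gain part of the linearized hard-sphere operator, is compact on $L^2(\R^3)$.

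\medskip

\noindent{\it Step 1.} Tails. Let $S=\{|\xi-\xi_0|\le r,\ |\xi_*-\xi_0|\ge R\}$. Then $\|1_SF\|^2$ is $\rho/2$ times the left side of \eqref{tail}. On $S$ we have $|w|\ge R/2$, so $\|1_S(F-\Pi F)\|^2\le\CD/R$.

A sphere of radius at least $R/4$ has at most the fraction $Cr^2/R^2$ of its area in a ball of radius $r$. Thus $\Pi1_S\le Cr^2/R^2$, and
\[
\|1_S\Pi F\|^2=\int(\Pi1_S)(\Pi F)^2\le C\rho^2r^2/R^2 .
\]
This proves \eqref{tail}.

\medskip

\noindent{\it Step 2.} A nonzero limit. By translation and scaling, it suffices to prove \eqref{cerc} when $\rho=r=1$ and $\xi_0=0$. Suppose it fails. Then there is a sequence $f_n$ with $\CD_n/d_n^2\to0$, where $d_n^2\le1$ is the left side of \eqref{cerc}. In particular $\CD_n\to0$.

Let $\zeta=\min(|w|,1)$, and let $\|\cdot\|_\zeta$ and $\langle\cdot,\cdot\rangle_\zeta$ refer to $L^2(\R^6,\zeta)$. No unit ball contains more than half of the mass, so $\|F_n\|_\zeta^2\ge1/2$. Hence $\|\Pi F_n\|^2_\zeta\ge1/2-o(1)$. By \eqref{tail}, there is $R$ such that $\psi_n=\phi_n1_{|\xi|\le R}$ satisfies $\|\Pi(\psi_n\otimes\psi_n)\|_\zeta\ge1/2$ for large $n$.

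Set $u_n(s,y)=\int e^{i(y\cdot\xi+s|\xi|^2)}\psi_n(\xi)d\xi$. In three dimensions, $|w|\,d\sigma$ is a constant multiple of the measure $\de(\xi+\xi_*-\xi'-\xi_*')\,\de(|\xi|^2+|\xi_*|^2-|\xi'|^2-|\xi_*'|^2)\,d\xi'd\xi_*'$. Plancherel's theorem therefore gives
\[
\int|w|\,\big(\Pi(\psi_n\otimes\psi_n)\big)^2=c\,\|u_n\|_{L^4(\R^4)}^4 .
\]
Strichartz's inequality \cite{St} states that $\|u_n\|_{L^{10/3}(\R^4)}\le C\|\psi_n\|$. Also $\|u_n\|_{L^\infty}\le\|\psi_n\|_{L^1}$. It follows that $1/4\le C\|\psi_n\|_{L^1}^{2/3}$.

So a subsequence of $\phi_n$ converges weakly in $L^2$ to some $\phi\ne0$. Then $F_n\rightharpoonup\phi\otimes\phi$ and $(I-\Pi)(\phi\otimes\phi)=0$. Hence $\phi=\sqrt M$ for a Maxwellian $M$.

\medskip

\noindent{\it Step 3.} Linearization. By the inverse function theorem, there are Maxwellians $M_n\to M$ such that $g_n=\phi_n-\sqrt{M_n}$ is orthogonal to $(1,\xi,|\xi|^2)\sqrt M$. We have $g_n\rightharpoonup0$ and $\|g_n\|\ge d_n$. Put $k_n=g_n/\|g_n\|$ and
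\[
G_n=\frac{F_n-\sqrt{M_n}\otimes\sqrt{M_n}}{\|g_n\|}=\sqrt{M_n}\otimes k_n+k_n\otimes\sqrt{M_n}+g_n\otimes k_n .
\]
Then $\|(I-\Pi)G_n\|_\zeta^2\le\CD_n/d_n^2\to0$. If $k$ is a weak limit of $k_n$, it follows that $k/\sqrt M$ is a collision invariant. By orthogonality $k=0$, so $k_n\rightharpoonup0$.

The compactness of $\mathsf K$ gives $\|\Pi(\sqrt M\otimes k_n)\|_\zeta^2\le\langle k_n,\mathsf Kk_n\rangle\to0$. Therefore $\langle G_n,\sqrt M\otimes k_n\rangle_\zeta\to0$. But this quantity equals
\[
\int k_n^2(\xi_*)\Big(\int\zeta\sqrt M\,\phi_n\,d\xi\Big)d\xi_*+\int_{\R^6}\zeta\,(k_n\sqrt M)(\xi)\,(k_n\sqrt{M_n})(\xi_*) .
\]
The functions $\zeta(\cdot,\xi_*)\sqrt M$ form a precompact family in $L^2$. So the inner integral in the first term converges, uniformly in $\xi_*$, to $\int\zeta M\,d\xi\ge c>0$. For the same reason, the second term tends to zero. Since $\|k_n\|=1$, this is a contradiction.
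\end{proof}

\bigskip

\noindent{\it 5.2 The Korn-type inequality.} We use the edges of Section 2. Let $\CK$ be the compact set of $(t,x,\xi,s)$, with $t\in J$ and $s\in[s_0/2,s_0]$, whose characteristic stays in $\overline\Omega$. To $\Theta_p=(\al_p,b_p,\beta_p)\in\R^5$ associate the polynomial $\Psi_p$ in \eqref{psi}.

\begin{theorem}\label{thm.korn}
Assume {\rm(V1)} and {\rm(V2)}. There are constants $C$ and $N_0$ with the following property. For any measurable function $p\mapsto\Theta_p$, any $\eta>0$ and any $\sigma\in(0,1)$, the set of edges in $\CK$ such that
\begin{gather*}
|\Psi_p(\xi)-\Psi_{p'}(\xi')|\le\eta,\\
|b_p|+|b_{p'}|+|\al_p-\al_{p'}|+|\beta_p-\beta_{p'}|>C\eta\sigma^{-N_0}
\end{gather*}
has measure at most $\sigma$.
\end{theorem}

\begin{proof}
We reduce the problem to a finite linear system, by the counting argument of K\H{o}v\'ari--S\'os--Tur\'an \cite{KST}.

\medskip

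\noindent{\it Step 1.} Exact solutions. Let $\Psi=a+b\cdot\xi+c|\xi|^2$ have analytic coefficients on a ball in $(t,x)$ on which $V$ is analytic, and suppose that $(\pa_t+\ST)\Psi=0$. We claim that $\Psi=\al-\beta h$ with constants $\al,\beta$. The computation goes back to Boltzmann; see \cite{C6}. Comparing powers of $\xi$ gives
\[
\na c=0,\qquad\pa_ib_j+\pa_jb_i=-2\dot c\,\de_{ij},\qquad\pa_tb+\na a=2c\na V,\qquad\pa_ta=b\cdot\na V .
\]
The first two equations give $c=c(t)$ and $b=-\dot c\,x+k(t)\times x+b_0(t)$. The third shows that $k$ is constant and that
\[
a=2cV+\tfrac12\ddot c\,|x|^2-\dot b_0\cdot x+a_0(t).
\]
The last equation becomes
\[
\dot c\,(2V+x\cdot\na V)-k\cdot(x\times\na V)-b_0\cdot\na V+\tfrac12\dddot c\,|x|^2-\ddot b_0\cdot x+\dot a_0=0 .
\]
By analyticity this holds for all $x\in\Omega$. Then (V2) gives $\dot c=\dot a_0=0$ and $k=b_0=0$, which proves the claim.

\medskip

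\noindent{\it Step 2.} Finite configurations. In the variables $(p,p')$, cover $\CK$ by finitely many products $O\times O'$ of small closed balls in $\R^4$. Choose them so that the velocities $\xi(p,p')$ and $\xi'(p,p')$ of the connecting characteristic are analytic near $O\times O'$. By \eqref{flow}, the maps $p'\mapsto\xi(p,p')$ and $p\mapsto\xi'(p,p')$ are open.

Fix one product. For $z=(p_1,\dots,p_n,p_1',\dots,p_n')\in O^n\times O'^n$, consider the linear map $\mathbb A(z):\R^{10n}\to\R^{n^2}$ given by
\[
(\Theta_{p_i},\Theta_{p_j'})_{i,j\le n}\longmapsto\Big(\Psi_{p_i}\big(\xi(p_i,p_j')\big)-\Psi_{p_j'}\big(\xi'(p_i,p_j')\big)\Big)_{i,j\le n}.
\]
Its entries are analytic in $z$. Since $h$ is conserved, its kernel contains the plane $\CN$ on which all the $\Theta$'s equal one vector $(\al,0,\beta)$. We claim that $\ker\mathbb A(z)=\CN$ for some $n$ and some $z$.

Call five velocities \emph{determining} if a combination of $1,\xi,|\xi|^2$ that vanishes at all five is zero. Every open set contains such a quintuple, and the condition is open. So we can choose $p_1',\dots,p_5'\in O'$ and an open ball $O_1\subset O$ such that $(\xi(p,p_j'))_{j\le5}$ is determining for all $p\in O_1$. Next choose $p_1,\dots,p_5\in O_1$ and an open ball $O_1'\subset O'$ such that $(\xi'(p_i,p'))_{i\le5}$ is determining for all $p'\in O_1'$. Let $(p_i)_{i>5}$ be dense in $O_1$ and $(p_j')_{j>5}$ dense in $O_1'$. Let $\CN_n$ be the kernel for the first $n$ points of each sequence.

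For $n\ge5$, an element of $\CN_n$ is determined by $\Theta_{p_1'},\dots,\Theta_{p_5'}$. So the spaces $\CN_n$ form a decreasing sequence of subspaces of $\R^{25}$, and this sequence stabilizes. For large $n$, each element of $\CN_n$ therefore extends to a solution of the equations for all $i$ and $j$.

Take such a solution. The five equations with $j\le5$ show that $\Theta_{p_i}$ is the value at $p_i$ of an analytic function on $O_1$. Likewise $\Theta_{p_j'}$, for $j>5$, is the value of an analytic function on $O_1'$. By density,
\[
\Psi_p(\xi(p,p'))=\Psi_{p'}(\xi'(p,p'))\qquad\text{on }O_1\times O_1'.
\]
Moving $p$ along the characteristic, with $p'$ fixed, gives $(\pa_t+\ST)\Psi=0$ on $O_1$ for an open set of $\xi$, hence for all $\xi$. By Step 1, $\Theta=(\al,0,\beta)$ on $O_1$. Since $p\mapsto\xi'(p,p_j')$ is open, each $\Theta_{p_j'}$ equals the same vector. This proves the claim.

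\medskip

\noindent{\it Step 3.} Counting. Fix $n$ as in Step 2. Some minor $\Delta(z)$ of $\mathbb A(z)$, of order $10n-2$, is an analytic function that does not vanish identically. The product of the $10n-2$ largest singular values of $\mathbb A(z)$ is at least $|\Delta(z)|$, and each of them is bounded. Hence, wherever $\Delta(z)\neq0$,
\begin{equation}\label{sing}
{\rm dist}(\Theta,\CN)\le C|\mathbb A(z)\Theta|/|\Delta(z)|\qquad(\Theta\in\R^{10n}).
\end{equation}
A nonzero analytic function on a neighborhood of the compact connected set $O^n\times O'^n$ satisfies the sublevel estimate
\[
|\{z:|\Delta(z)|\le\lambda\}|\le C\lambda^\theta\qquad(\lambda>0)
\]
for some $\theta>0$. This is a standard consequence of the Weierstrass preparation theorem.

Suppose that the set of edges in the theorem has measure greater than $\sigma$. Then its image meets one of the products $O\times O'$ in a set $\mathcal B$ of measure at least $c\sigma$. Two applications of Jensen's inequality give
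\[
\int_{O^n\times O'^n}\prod_{i,j\le n}1_{\mathcal B}(p_i,p_j')\,dz\ge c\,\sigma^{n^2}.
\]
By the sublevel estimate, there is a configuration $z$ with $(p_i,p_j')\in\mathcal B$ for all $i,j$ and with $|\Delta(z)|\ge c\sigma^{n^2/\theta}$. For this configuration $|\mathbb A(z)\Theta|\le n\eta$. So \eqref{sing} yields
\[
|b_{p_1}|+|b_{p_1'}|+|\al_{p_1}-\al_{p_1'}|+|\beta_{p_1}-\beta_{p_1'}|\le C'\eta\,\sigma^{-n^2/\theta}.
\]
If $C$ and $N_0$ exceed the values of $C'$ and $n^2/\theta$ for each of the finitely many products, this contradicts $(p_1,p_1')\in\mathcal B$.
\end{proof}

\end{document}
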